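\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{conj}[theor]{Conjecture}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\QQ}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\nS}{\mathrm{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
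\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\pure}{\mathrm{p}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ol}{\overline}
\newcommand{\wT}{\widehat{T}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Square-tiled surfaces with simple zeros]{Square-tiled surfaces with simple zeros: heights, Galois orbits and Andr\'e--Oort}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a curve of genus $g$ covering a CM elliptic curve with degree $d$, with simple ramification over a single point. We show that its Faltings height is polynomially bounded in terms of $\log d$ and of the degree of its field of definition. If the elliptic curve occurs only once in the Jacobian, it follows that the Galois orbit of the cover grows like a power of $d$. For these points we prove the Andr\'e--Oort conjecture of Klingler and Lerer in the principal stratum, in every genus and for every subvariety not ruled by isoperiodic curves.
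\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Andr\'e--Oort conjecture for strata}
Let $C$ be a smooth projective complex curve of genus $g\geq 2$, and let $\omega$ be a non-zero holomorphic one-form on $C$ with set of zeros $Z$. The pairs $(C,[\omega])$, with $\omega$ taken up to scaling and with prescribed orders of zeros, form an algebraic variety called a stratum. The integrals of $\omega$ over a basis of $H_1(C,Z;\ZZ)$ are local projective coordinates on it. Following Klingler and Lerer \cite{KL}, an irreducible subvariety of a stratum is \emph{bi-algebraic} if it is also algebraic in these coordinates, and \emph{$\oQ$-bi-algebraic} if both descriptions are defined over $\oQ$. The $\oQ$-bi-algebraic points are called \emph{arithmetic}. They are the analogues of the CM points of a Shimura variety.

\begin{conj}[{\cite[Conjecture 2.13]{KL}}]\label{AO}
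An irreducible subvariety of a stratum in which the arithmetic points are Zariski dense is $\oQ$-bi-algebraic.
\end{conj}

The method of Pila and Zannier \cite{PZ} for such statements needs two inputs. The first is an Ax--Lindemann theorem. It was conjectured in \cite{KL} and proved by Bakker and Tsimerman \cite{BT}. The second is a lower bound for the Galois orbits of arithmetic points, and it is the subject of this paper. For other work on the questions of \cite{KL}, see Deroin--Matheus \cite{DM}, who show that bi-algebraic subvarieties need not be linear, and Benirschke \cite{Ben}, who proves cases of an analogue of Conjecture~\ref{AO} for meromorphic differentials in genus zero.

\subsection{Arithmetic points of degree one}\label{degone}
Let $A_{[\omega]}$ be the quotient of $\Jac C$ by the largest abelian subvariety on which $\omega$ vanishes. Its dimension is the \emph{degree} of $(C,[\omega])$. By \cite[Theorem 2.2]{KL}, a point $s=(C,[\omega])$ of degree one is arithmetic exactly when $A_{[\omega]}$ has complex multiplication and the differences of the zeros of $\omega$ are torsion in $A_{[\omega]}$. The relative periods of $\omega$ then generate a lattice $L\subset\CC$. Integration from a zero defines a cover
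\[
f_s: C\longrightarrow E_s:=\CC/L
\]
of a CM elliptic curve, branched only over the origin. We write $d(s)$ for its degree and $\Delta(s)$ for the absolute value of the discriminant of $\End(E_s)$. When $L=\ZZ[i]$, the point $s$ is a \emph{square-tiled surface}, or origami, with $d(s)$ squares. The arithmetic points of degree one are dense in every stratum \cite[Proposition 2.4]{KL}.

\medskip
The Andr\'e--Oort theorem for Shimura varieties does not apply to these points, because the complement of $E_s$ in $\Jac C$ need not have complex multiplication. As in Tsimerman's work \cite{Ts}, large Galois orbits would follow from the isogeny estimates of Masser and W\"ustholz if one could bound the height of $C$ by an arbitrarily small power of $d(s)$. The general bounds for Belyi curves \cite{Ja} give a large power, which is of no use here. The closest results concern curves in $\cA_2$ and their points with a CM elliptic factor: see Daw--Orr \cite{DO}, and \cite{OAI} for the removal of their boundary hypothesis. They rely on the base being one-dimensional.

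\section{Results}

We fix $g\geq 2$ and put $n=2g-2$. We denote by $\nS$ the \emph{principal stratum}, where $\omega$ has $n$ simple zeros. It has dimension $4g-4$ and is open and dense in the projectivized Hodge bundle. We write $h(C)$ for the maximum of $1$ and the stable Faltings height of $C$.

\subsection{Heights}
Our main result is a height bound valid on the whole stratum.

\begin{theor}\label{height}
Let $k$ be a number field of degree $D$, and let $E/k$ be an elliptic curve with geometric complex multiplication by a maximal order. Let $f:C\to E$ be a cover of degree $d$ and genus $g$ defined over $k$. Suppose that all the ramification points of $f$ are simple and lie over the origin. Then
\[
h(C)\leq c(g)\, D\,\log d\,\bigl(\log (Dd)+h(E)\bigr),
\]
where $c(g)$ depends only on $g$.
\end{theor}

The proof is an arithmetic version of the following argument. On a complex projective surface, a non-zero class in $H^1(\cO)$ cannot vanish on the support of a nef and big divisor (Ramanujam \cite{Ra}). On a semistable model of $C$, take the divisor of $\omega=f^*\omega_E$ and the class $u$ pulled back from $H^1(E,\cO)$. The class $u$ is trivial along the horizontal components of the divisor, since they map to the origin. At a supersingular place it vanishes on the vertical components too, since there $f$ factors through Frobenius. At an ordinary place we show that there are no vertical components, unless the residue characteristic is small or divides $d$. So the canonical class cannot be very positive.

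The main tool for the last step is the arithmetic Bogomolov inequality of Miyaoka, Moriwaki \cite{Mo} and Soul\'e \cite{So}. We use it as in Soul\'e's vanishing theorem \cite{So}, but for a small fraction of the canonical divisor, in the manner of Kawamata and Viehweg. The principle that bad reduction of a cover forces ramification of its field of definition is familiar from the work of Raynaud, Wewers \cite{We} and Zapponi \cite{Za}. The form of it that we need is proved here directly.

\subsection{Galois orbits}

\begin{defi}
We denote by $\Sigma\subset\nS(\oQ)$ the set of arithmetic points of degree one and \emph{multiplicity one}: those for which $E_s^2$ is not an isogeny factor of $\Jac C$.
\end{defi}

Multiplicity one is a genericity condition, and the square-tiled surfaces in $\Sigma$ are Zariski dense in $\nS$ (Remark~\ref{dense}).

\begin{theor}\label{galois}
There are constants $c,\kappa>0$ depending only on $g$ such that every $s=(C,[\omega])\in\Sigma$ satisfies
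\[
\max\{d(s),\ \Delta(s),\ h(C)\}\leq c\,[\QQ(s):\QQ]^{\kappa}.
\]
In particular $\Sigma$ has only finitely many points of bounded degree over $\QQ$.
\end{theor}

Thus a square-tiled surface in $\Sigma$ with $d$ squares has at least $(d/c)^{1/\kappa}$ Galois conjugates. M\"oller \cite{Moe} proved that the Galois action on origamis of all genera is faithful. We know of no earlier lower bound for its orbits in a given stratum.

\subsection{Distribution of arithmetic points}

\begin{theor}\label{finite}
Let $Y\subset\nS$ be any closed subvariety. All but finitely many points of $\Sigma\cap Y$ lie on a bi-algebraic subvariety of positive dimension contained in $Y$.
\end{theor}

An algebraic curve in $\nS$ is \emph{isoperiodic} if the absolute periods of $\omega$ are locally constant along it, up to scaling. An irreducible $Y$ is \emph{isoperiodically ruled} if its isoperiodic algebraic curves are not contained in a countable union of proper subvarieties of $Y$.

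\begin{theor}\label{main}
Let $Y\subset \nS$ be an irreducible closed subvariety which is not isoperiodically ruled. If $\Sigma\cap Y$ is Zariski dense in $Y$, then $Y$ is $\oQ$-bi-algebraic.
\end{theor}

There is no restriction on the genus, on the dimension of $Y$, or on its boundary. The first hypothesis holds as soon as $Y$ contains one point with $A_{[\omega]}=\Jac C$, for instance one point with simple Jacobian (Lemma~\ref{notruled}). When the monodromy is large, the conclusion can be made explicit.

\begin{cor}\label{curves}
Let $M\subset\cM_g$ be an irreducible closed subvariety whose monodromy is Zariski dense in $\mathbf{Sp}_{2g}$. If the curves of $M$ underlying points of $\Sigma$ are Zariski dense in $M$, then $M$ is $\cM_g$ or the hyperelliptic locus.
\end{cor}

For example, these curves are not Zariski dense in the locus of curves with a vanishing theta-null for $g\geq 4$, nor in the trigonal locus for $g\geq 5$.

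\subsection{What remains open}
We do not prove Conjecture~\ref{AO} in full. The local analysis needs simple zeros (Remark~\ref{simple}) and degree one. Multiplicity one plays no role in Theorem~\ref{height}, but we need it to apply the isogeny estimates. For isoperiodically ruled subvarieties we obtain only Theorem~\ref{finite}.

\subsection{Organization of the paper}
Section~\ref{prelim} fixes notation and recalls two inequalities of Arakelov theory. Section~\ref{local} studies the reduction of the covers at finite places. Section~\ref{global} proves Theorems~\ref{height} and~\ref{galois}. Section~\ref{distribution} proves Theorems~\ref{finite} and~\ref{main} and Corollary~\ref{curves}.

\section{Preliminaries}\label{prelim}

\subsection{The principal stratum}\label{stratum}
We number the zeros $P_1,\dots,P_n$ of $\omega$, add a level $3$ structure, and take a connected component. This replaces $\nS$ by a finite cover, which does not affect our statements. Then $\nS$ is a smooth fine moduli space over a number field.

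The groups $V=H^1(C,Z;\QQ)$ form an admissible variation of mixed Hodge structure on $\nS$, with
\[
0\to W_0\to V\to H:=H^1(C,\QQ)\to 0,\qquad F^1V_\CC=H^0(C,\Omega^1_C).
\]
The local system $W_0$ is constant. The Gauss--Manin connection is algebraic and defined over the field of definition of $\nS$. We write $\omega^\pure$ for the image of $\omega$ in $H_\CC$. Parallel transport of $[\omega]$ defines the period map $\Pi$, a local biholomorphism from a neighbourhood of any $z\in\nS(\CC)$ to $\proj V_{z,\CC}$; see \cite[Section 3]{KL}.

At a smooth point $y$ of a subvariety $Y$, let $\wT_yY\subset V_{y,\CC}$ be the span of $\omega$ and of its first derivatives along $Y$. For the fibres of $\nS\to\cM_g$ this space is $F^1$. Hence, if $\wT Y\subset F^1$ along an irreducible $Y$, the curve $C$ is constant on $Y$.

\subsection{Two inequalities on arithmetic surfaces}
Sums indexed by $\sigma$ run over the complex embeddings of the ground field. Until the end of Section~\ref{global}, implied constants depend only on $g$.

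\begin{theor}[Miyaoka, Moriwaki, Soul\'e]\label{bogomolov}
Consider a regular projective arithmetic surface with geometrically connected generic fibre. Let $\ol\cS$ and $\ol\cQ$ be hermitian line bundles on it, and let $0\to\cS\to\cF\to\cQ\to0$ be an extension such that $\cF$ is semistable on the geometric generic fibre. Let $(\beta_\sigma)$ be a conjugation invariant family of smooth $(0,1)$-forms with values in $\Hom(\cQ,\cS)$ representing the extension class. Then
\[
(\ol\cQ-\ol\cS)^2\leq c_0\sum_\sigma\int|\beta_\sigma|^2
\]
for an absolute constant $c_0>0$.
\end{theor}

Indeed, $\beta$ determines a smooth splitting, hence a metric on $\cF$. For this metric $\hat c_1=\ol\cS+\ol\cQ$, and the Bott--Chern term $\hat c_2-\ol\cS\cdot\ol\cQ$ is a universal multiple of $\sum_\sigma\int|\beta_\sigma|^2$ (\cite[\S7]{Mo}, \cite{So}). The statement is then the inequality $\hat c_1^2\leq4\hat c_2$ of \cite[Main Theorem]{Mo}. It will matter that $c_0$ does not depend on the genus.

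\medskip
Now let $C/k$ be a curve of genus $g$ with a stable model over $\cO_k$, and let $\cK^\st$ be the dualizing sheaf of this model. On each $C_\sigma$ put $\nu_\sigma=\sum_j|\eta_j\wedge\bar\eta_j|$, where $(\eta_j)$ is an orthonormal basis of holomorphic one-forms. This is a smooth positive area form of mass $g$. We metrize $\cK^\st$ by $\|\eta\|^2=|\eta\wedge\bar\eta|/\nu_\sigma$.

\begin{prop}[Bost]\label{bost}
One has $\displaystyle \frac{(\ol\cK{}^\st)^2}{[k:\QQ]}\geq\frac{4(g-1)}{g}\,h(C)-O(1)$.
\end{prop}

\begin{proof}
Blow up the base ideal of the canonical system, which is vertical. We get a morphism $\phi$ to the projective space of the hermitian bundle $H^0(\cK^\st)$, and an isometry $\phi^*\ol{\cO(1)}=\ol\cK{}^\st(-T)$ with $T$ effective and vertical. Both bundles are nef on the fibres, so $(\ol\cK{}^\st)^2\geq(\phi^*\ol{\cO(1)})^2$.

The cycle $\phi_*C$ is a canonical curve or twice a rational normal curve. It is Chow semistable by \cite[Theorem 4.12]{Mu} and Clifford's theorem. By \cite[Theorem I]{Bo}, the height of such a cycle, divided by twice its degree, is at least the slope of $H^0(\cK^\st)$ minus $O([k:\QQ])$. The degree is $2g-2$, and the slope is $[k:\QQ]\,(h(C)/g+O(1))$.
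\end{proof}

\section{Reduction of torus covers}\label{local}

\subsection{The vertical divisor of $\omega$}\label{setup}
Let $f:C\to E$ be as in Theorem~\ref{height}. After an extension of $k$ of degree $O(1)$, the ramification points $P_1,\dots,P_n$ are rational, $C$ has semistable reduction, and $E$ extends to an elliptic scheme $\cE$ over $\cO_k$. We call $O$ its zero section.

Let $\cC$ be the minimal desingularization of the stable model of the pointed curve $(C,P_1,\dots,P_n)$, and let $\cK$ be its dualizing sheaf. The $P_i$ extend to disjoint sections of the smooth locus, and we write $Z=\sum P_i$. As $\cC$ is regular and the fibres of $\cE$ contain no rational curve, $f$ extends to a morphism $\cC\to\cE$. The natural map $f^*\Omega^1_{\cE/\cO_k}\to\cK$ vanishes along a divisor
\[
Z+B,\qquad B=\sum_X\mu_X X\geq0,
\]
where $X$ runs over the components of the closed fibres. We have $\mu_X>0$ if and only if $f|_X$ is constant or inseparable. The function $\mu$ is a variant of the different function studied in \cite{CTT}.

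\medskip
For the rest of this section we fix a place of $k$ above a prime $p$, with ramification index $e$. We extend scalars to the ring of integers $\cO$ of the completed maximal unramified extension at this place, with uniformizer $\pi$. Let $\omega_E$ generate $\Omega^1_{\cE/\cO}$ and put $\omega=f^*\omega_E$. For a component $X$ of the special fibre, let $r_X$ be its number of nodes and $n_X=Z\cdot X$. By construction of $\cC$,
\begin{equation}\label{stable}
X\simeq\proj^1\quad\Longrightarrow\quad r_X+n_X\geq3\ \text{ or }\ (r_X,n_X)=(2,0).
\end{equation}

\begin{lem}\label{nodes}
The two branches at a node have different multiplicities in $B$. In particular every component $X$ is smooth.
\end{lem}

\begin{proof}
The completed local ring at the node is $\cO[[w,w']]/(ww'-\pi)$, and $dw/w$ generates $\cK$. Its elements have Laurent expansions in $w$, and the constant term of a unit is a unit. Let $T$ be the pull-back of a formal parameter of $\cE$ at the image of the node. Then $\omega=\sum_{j\geq1}c_jT^{j-1}dT$ with $c_j\in\cO$. Since $jT^{j-1}dT$ is exact, $\omega/(dw/w)$ has constant term zero. If both multiplicities were equal to $\mu$, this function would be $\pi^\mu$ times a unit.
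\end{proof}

\begin{lem}\label{mult}
For every $X$ one has $\mu_X\leq4e\lfloor\log_pd\rfloor$.
\end{lem}

\begin{proof}
Suppose first that $f$ does not contract $X$. At a general point of $X$, the map $f$ is given in formal parameters by $T=\sum a_jw^j\in\cO[[w]]$, and $a_l$ is a unit for some $1\leq l\leq d$. The series $dT/dw$ has the coefficient $la_l$, so
\begin{equation}\label{noncontracted}
\mu_X\leq e\lfloor\log_pd\rfloor.
\end{equation}

For the other components we use a maximum principle. Write $f^*O=2Z+Z'+B'$, with $Z'\geq0$ horizontal and $B'=\sum\mu'_XX$ vertical. If a function is divisible by $\pi^{j}$ along $X$, so is its differential. Hence $\mu_X\geq\mu_X'$, and $y_X:=4\mu_X-3\mu'_X$ satisfies $y_X\geq\mu_X$. If $X$ is contracted, then $f^*O\cdot X=0$. Using $B\cdot X=\cK\cdot X-n_X$, we get
\[
\sum_{X'\neq X}(y_{X'}-y_X)\,X'\cdot X=(4B-3B')\cdot X=4\,\cK\cdot X+2n_X+3Z'\cdot X\geq0.
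\]
The last inequality holds because $\cK\cdot X\geq0$ unless $X\simeq\proj^1$ and $r_X=1$, in which case $\cK\cdot X=-1$ and $n_X\geq2$.

Thus, if $y$ is maximal at a contracted component, it is maximal at all its neighbours. The special fibre is connected and is not contracted. So $y$ attains its maximum at a non-contracted component, where $y_X=4\mu_X$. We conclude by \eqref{noncontracted}.
\end{proof}

\subsection{Ordinary places}

\begin{prop}\label{ordinary}
Suppose that $\cE$ has ordinary reduction, that $p\nmid d$, and that $\mu_X<p$ for all $X$. Then $B=0$ at this place.
\end{prop}

\begin{proof}
Suppose not, and choose $X$ with $\mu:=\mu_X>0$ maximal. Since $p\nmid d$, the map $f$ is non-constant and separable on some component. So $X$ is not the whole fibre, and the divisor $N\subset X$ of its nodes is non-zero.

Let $\eta$ be the restriction of $\pi^{-\mu}\omega$ to $X$. It is a meromorphic one-form whose zeros are simple and are the points of $Z_X=Z\cap X$. At a node joining $X$ to $X'$ it has a pole of order $1+\mu-\mu_{X'}$, which is at least $2$ by Lemma~\ref{nodes}. It has no other pole. Therefore $n_X\geq2g(X)-2+2r_X$, and \eqref{stable} gives $Z_X\neq\emptyset$.

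\medskip
\noindent\textbf{Step 1}: \emph{there are a holomorphic form $\eta_0$ on $X$ and a function $\varphi\in H^0(X,\cO_X(\mu N-Z_X))$ with}
\begin{equation}\label{decomposition}
\eta=d\varphi+\eta_0 .
\end{equation}

Let $\cI$ be the ideal of $X$ in $\cC$. We have $\cI^i/\cI^{i+1}=\pi^i\cO_X(iN)$ and $d(\cI^i)\subset\cI^i\cK$. We work on the thickening $X_\mu$ of $X$ defined by $\cI^{\mu+1}$.

The prime $p$ splits in the CM field, and $\cE$ has multiplication by the maximal order. So for $a\geq1$ the group $\cE[p^a]$ has an \'etale direct factor of order $p^a$. Let $\cE_a$ be the quotient of $\cE$ by this factor, and let $\Phi_a:\cE_a\to\cE$ be the dual of the quotient map. The reduction of $\Phi_a$ is purely inseparable of degree $p^a$, and $\Phi_a^*\omega_E=p^a\omega_a$ for a generator $\omega_a$ of $\Omega^1_{\cE_a/\cO}$.

Write $f|_X=\Phi_a\circ\psi$ with $\psi:X\to\cE_a$ and $a\geq1$, as follows. If $f|_X$ is not constant, choose $a$ so that $\psi$ is separable. If it is constant, its value is $O$ because $Z_X\neq\emptyset$; then take $\psi=O$ and any $a$ with $ae>\mu$. In both cases $\psi(Z_X)=O$. Cover $X_\mu$ by affine open sets $U_\alpha$. As $\cE_a$ is smooth, $\psi$ extends to $\cO$-morphisms $\psi_\alpha:U_\alpha\to\cE_a$ which send the subscheme $Z\cap U_\alpha$ to $O$.

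The map $f-\Phi_a\psi_\alpha$ is zero on $X$, so it is a point of the formal group of $\cE$ with values in $\cI/\cI^{\mu+1}$. Since $\mu<p$, the formal logarithm truncated in degree $\mu$ has integral coefficients. It defines a homomorphism $\log$ on such points. Put
\[
\chi_\alpha=\log(f-\Phi_a\psi_\alpha)\in H^0(U_\alpha,\cI/\cI^{\mu+1}).
\]
This function vanishes on $Z$, and
\begin{align}
\omega&\equiv d\chi_\alpha+p^a\psi_\alpha^*\omega_a \pmod{\cI^{\mu+1}\cK},\label{congruence}\\
\chi_\alpha-\chi_\beta&=p^a\log(\psi_\beta-\psi_\alpha)\in p^a\cI\subset\cI^{ae+1}.\notag
\end{align}
So the $\chi_\alpha$ glue to a global section $\chi$ of $\cI/\cI^{b+1}$, where $b=\min(ae,\mu)$.

If $\chi$ lies in $\cI^i$ with $i\leq b$, its class modulo $\cI^{i+1}$ is $\pi^i\varphi$ for some $\varphi\in H^0(X,\cO_X(iN-Z_X))$. If $\varphi\neq0$, it has a zero, hence a pole. The order of this pole is less than $p$, so $d\varphi$ has a pole too. For $i<b$, \eqref{congruence} gives $d\varphi=0$, hence $\varphi=0$. By induction we may take $i=b$.

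If $b=ae<\mu$, then \eqref{congruence} says that $d\varphi$ is a non-zero multiple of the non-zero holomorphic form $\psi^*\omega_a$. We have just seen that this is impossible. So $b=\mu$, and \eqref{congruence} gives \eqref{decomposition}, with $\eta_0$ a multiple of $\psi^*\omega_a$.

\medskip
\noindent\textbf{Step 2}: \emph{the decomposition \eqref{decomposition} is impossible.}

At each node, the pole of $\varphi$ has order exactly one less than that of $\eta$. Moreover $\varphi$ vanishes at the zeros of $\eta$, which are simple. Hence $\varphi/\eta$ is a non-zero regular vector field on $X$ vanishing on $N$. This forces $X\simeq\proj^1$, so $\eta_0=0$ and $\eta=d\varphi$. Then $\varphi$ vanishes to order at least two on $Z_X$, and the vector field vanishes on $Z_X$ as well. We get $r_X+n_X\leq2$ with $n_X\geq1$, contradicting \eqref{stable}.
\end{proof}

\begin{rem}\label{simple}
Step 2 is where simple zeros are essential. On the curve $y^2=x^3+1$, the form $dx+dx/y$ has a single zero, of order three, and the function $x$ vanishes there.
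\end{rem}

\subsection{Supersingular places}
The natural map $H^1(\cE,\cO_\cE(-O))\to H^1(\cE,\cO_\cE)$ is an isomorphism. Since $f(Z)\subset O$, we obtain a pull-back map
\begin{equation}\label{pullback}
f^*:H^1(\cE,\cO_\cE)\longrightarrow H^1(\cC,\cO_\cC(-Z)).
\end{equation}

\begin{lem}\label{supersingular}
Suppose that $\cE$ has supersingular reduction, and let $R$ be the reduced divisor underlying $B$ at this place. Then the image of \eqref{pullback} restricts to zero in $H^1(R,\cO_R(-Z))$.
\end{lem}

\begin{proof}
Let $E_0$ be the special fibre of $\cE$, and let $F:E_1\to E_0$ be the Frobenius isogeny with target $E_0$. On each component of $R$, the map $f$ factors uniquely through $F$. As $F$ is bijective on points and $R$ is nodal, these factorizations glue to a morphism $R\to E_1$, which sends $Z\cap R$ to the origin. So the restriction of \eqref{pullback} to $R$ factors through
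\[
F^*:H^1(E_0,\cO_{E_0}(-O))\to H^1(E_1,\cO_{E_1}(-O)).
\]
This map is the Hasse invariant of $E_1$, which is zero.
\end{proof}

\section{Heights and Galois orbits}\label{global}

\subsection{The height bound: proof of Theorem~\ref{height}}
We return to the model $\cC$ over $\cO_k$ of Section~\ref{setup}, and still write $D=[k:\QQ]$. Note that $d\geq2$. Put
\[
m=\lceil4D\log_2d\rceil+g,\qquad M=\prod_{p\leq m\ \text{or}\ p\mid d}p^{4\lfloor\log_pd\rfloor}.
\]
The product has at most $2m$ factors, so $M^{1/m}\leq d^8$. Let $R$ be the reduced divisor underlying the part of $B$ at the supersingular places.

By Lemma~\ref{mult}, all multiplicities of $B$ are less than $m$. By Proposition~\ref{ordinary}, $B$ vanishes at the ordinary places with $p>m$ and $p\nmid d$. At the other ordinary places, Lemma~\ref{mult} gives $B\leq\Div(M)$. Altogether
\begin{equation}\label{Bbound}
B\leq mR+\Div(M).
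\end{equation}
By Lemma~\ref{supersingular}, every class in the image of \eqref{pullback} lifts to $H^1(\cC,\cO_\cC(-Z-R))$.

The sheaf $\cK$ differs from the pull-back of $\cK^\st$ by an effective exceptional divisor. So the divisor of $f^*\Omega^1_{\cE/\cO_k}$ in this pull-back is $Z+B^\st$, with $B^\st$ vertical and $B^\st\leq B$.

\medskip
\noindent\textbf{Step 1}: \emph{an extension on a cover.}

Choose local equations $t_1,\dots,t_l\in k(C)$ of $Z+B^\st$ on a finite open cover of $\cC$. Let $\varpi:C'\to C$ be the Galois cover with function field $\oQ(C)(t_1^{1/m},\dots,t_l^{1/m})$, and let $\delta$ be its degree. Take a totally complex number field $k'\supset k$ over which this cover and the $t_j^{1/m}$ are defined. We may assume that $k'$ contains $M^{1/m}$ and that $\Omega^1_\cE$ has a generator $\omega_E$ over $\cO_{k'}$. Put $\omega=f^*\omega_E$, and let $u_E$ be the generator of $H^1(\cE,\cO_\cE)\otimes\cO_{k'}$ dual to $\omega_E$. Neither $\delta$ nor $[k':\QQ]$ will appear in the final estimate.

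Let $\cC'$ be a regular projective model of $C'$ over $\cO_{k'}$ which maps to $\cC$. The functions $t_j^{1/m}$ define a Cartier divisor $\Lambda$ on $\cC'$ with
\[
m\Lambda=\varpi^*(Z+B^\st).
\]
By \eqref{Bbound} we have $\Lambda\leq\varpi^*(Z+R)+\Div(M^{1/m})$. Lift $f^*u_E$ to $H^1(\cO_\cC(-Z-R))\otimes\cO_{k'}$, pull it back to $\cC'$, and multiply it by $M^{1/m}$. This gives a class in $H^1(\cC',\cO_{\cC'}(-\Lambda))$, that is, an extension
\[
0\to\cO_{\cC'}(-\Lambda)\to\cF\to\cO_{\cC'}\to0 .
\]

\medskip
\noindent\textbf{Step 2}: \emph{$\cF$ is semistable on $C'_{\oQ}$.}

We work over $\oQ$. Let $\cA$ be the extension of $\cO_C$ by $\cO_C$ with class $M^{1/m}f^*u_E$. It is not split. The bundle $\cF$ is a subsheaf of $\varpi^*\cA$. It is stable under the Galois group of $\varpi$, being generated by $\cO_{C'}(-\Lambda)$ and by the pull-back of an extension of $\cO_C$ by $\cO_C(-Z)$. Its slope is $-\delta(g-1)/m$, which is greater than $-\delta$.

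Suppose that $\cF$ is unstable. Its destabilizing line subbundle $\cN$ is unique, hence Galois stable. The saturation of $\cN$ in $\varpi^*\cA$ is therefore $\varpi^*\cN_0$ for a line subbundle $\cN_0\subset\cA$. If $\cN_0$ is the subbundle $\cO_C$, then $\cN=\cO_{C'}(-\Lambda)$, which does not destabilize. Otherwise $\cN_0$ injects into the quotient $\cO_C$, and $\deg\cN_0\leq-1$ since $\cA$ is not split. Then $\deg\cN\leq-\delta$, and again $\cN$ does not destabilize.

\medskip
\noindent\textbf{Step 3}: \emph{the norm of the extension class.}

We metrize $\cO_{\cC'}(\Lambda)$ by $\|1\|=\varpi^*\|\omega\|^{1/m}$, and denote the result by $\ol\Lambda$. Then $m\ol\Lambda$ is isometric to the pull-back of $\ol\cK{}^\st$. In particular the metric is smooth.

Fix $\sigma:k'\to\CC$ and put $a_\sigma=\int_{E_\sigma}|\omega_E\wedge\bar\omega_E|$. The class $u_E$ is represented by $\lambda\bar\omega_E$ for a constant $\lambda$ with $|\lambda|=2\pi/a_\sigma$. Let $z$ be the coordinate at $O$ with $dz=\omega_E$. Let $\theta$ be a standard cut-off function, equal to $1$ near $z=0$ and rescaled to a small disc. The form $\lambda(\bar\omega_E-\bar\partial(\theta\bar z))$ vanishes near $O$ and represents $u_E$ in $H^1(\cO_E(-O))$. Its modulus is at most an absolute constant times $|\lambda\omega_E|$.

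Let $\beta_\sigma$ be $M^{1/m}$ times the pull-back of this form to $C'_\sigma$. We make conjugate choices at conjugate embeddings. Then $\beta_\sigma$ is a smooth form with values in $\cO_{C'}(-\Lambda)$ representing $\cF$. Write $\int|\beta_\sigma|^2=\delta I_\sigma$. H\"older's inequality gives
\[
I_\sigma\ll\frac{M^{2/m}}{a_\sigma^2}\int_{C_\sigma}\|\omega\|^{2-2/m}\,\nu_\sigma\leq\frac{M^{2/m}}{a_\sigma^2}\,(d\,a_\sigma)^{1-1/m}g^{1/m}\ll d^{17}a_\sigma^{-1-1/m}.
\]
The average of $-\frac12\log a_\sigma$ is the Faltings height of $E$, up to a constant. Hence
\begin{equation}\label{average}
\frac1{[k':\QQ]}\sum_\sigma\log I_\sigma\leq17\log d+4h(E)+O(1).
\end{equation}

\medskip
\noindent\textbf{Step 4}: \emph{conclusion.}

We apply Theorem~\ref{bogomolov} with $\ol\cS=-\ol\Lambda$, and with $\cQ=\cO_{\cC'}$ metrized by the constants $\|1\|_\sigma^2=mI_\sigma$. The generic degree of $\Lambda$ is $\delta n/m$, so the inequality reads
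\[
\frac{\delta\,[k':k]}{m^2}\,(\ol\cK{}^\st)^2-\frac{\delta n}{m}\sum_\sigma\log(mI_\sigma)\leq c_0\sum_\sigma\frac{\delta I_\sigma}{mI_\sigma}.
\]
Multiply by $m^2/(\delta[k':\QQ])$ and use \eqref{average}:
\[
\frac{(\ol\cK{}^\st)^2}{[k:\QQ]}\leq mn\bigl(\log m+17\log d+4h(E)+O(1)\bigr).
\]
Since $m\ll D\log d$, Theorem~\ref{height} follows from Proposition~\ref{bost}. \qed

\subsection{Galois orbits: proof of Theorem~\ref{galois}}
Let $s\in\Sigma$, $k=\QQ(s)$, $D=[k:\QQ]$ and $d=d(s)$. The letter $\kappa$ denotes various constants depending only on $g$.

The curve $E_s$ is the quotient of $A_{[\omega]}$ by the finite group $T$ generated by the images of the $P_i-P_1$. So $A_{[\omega]}$, $E_s$ and $f_s$ are defined over $k$. The class number of $\End(E_s)$ is at most $D$, and Siegel's theorem gives $\Delta(s)\ll D^\kappa$. The group $T$ consists of $k$-rational torsion points of a CM elliptic curve, so $\#T\ll D^\kappa$ by \cite{Si}.

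Let $E$ be the quotient of $E_s$ by the kernel of the conductor ideal of $\End(E_s)$. It is defined over $k$ and has multiplication by the maximal order. The isogeny $E_s\to E$ has degree at most $\Delta(s)^{1/2}$, and $h(E)\ll\Delta(s)^{1/2}$. Theorem~\ref{height}, applied to $C\to E$, gives
\begin{equation}\label{hlog}
h(C)\ll D^\kappa(\log d)^2 .
\end{equation}

Let $d_0=d/\#T$ be the degree of $C\to A_{[\omega]}$. Let $A'$ be the kernel of $\Jac C\to A_{[\omega]}$, and let $E'\subset\Jac C$ be the dual elliptic subvariety. The composite $E'\to A_{[\omega]}$ is identified with multiplication by $d_0$. So the addition map $E'\times A'\to\Jac C$ has degree $d_0^2$. By multiplicity one, there is no non-zero homomorphism between $E'$ and $A'$. Hence every isogeny $E'\times A'\to\Jac C$ factors through the addition map.

By the isogeny estimates (\cite{MW}, \cite[Th\'eor\`eme 1.4]{GR}), some such isogeny has degree $\ll(D\,h(C))^\kappa$. With \eqref{hlog} we get $d\ll(D\log d)^\kappa$, hence $d\ll D^\kappa$, and then $h(C)\ll D^\kappa$.

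Finally, bounded $\Delta(s)$ leaves finitely many curves $E_s$. Each of them has finitely many covers of bounded degree branched only over the origin. \qed

\begin{rem}\label{dense}
Let us indicate why the square-tiled surfaces in $\Sigma$ are Zariski dense in $\nS$; this is not used in the proofs. Fix $d\geq2$ and a prime $p>d$ with $p\equiv3\bmod4$, so that $E=\CC/\ZZ[i]$ is supersingular at $p$. The covers of $E$ of degree $d$ with $n$ simple branch points which are surjective on fundamental groups form an irreducible family \cite{GK}. As $p>d$, this family remains finite \'etale over the space of branch points modulo $p$. It degenerates to a cyclic \'etale cover of $E$ with $g-1$ pairs of points glued. Hence, on a component of its reduction, the general Jacobian has $p$-rank $g-1$ and contains $E$ only once. Lifting the branch points of such covers over $\ol{\mathbb F}_p$ to torsion points gives a Zariski dense set of points of $\Sigma$ in the family. As $d$ varies, these families are dense in $\nS$.
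\end{rem}

\section{Distribution of arithmetic points}\label{distribution}

\subsection{Algebraic curves in the period charts}
Let $Y\subset\nS$ be a closed subvariety, and let $k_0$ be a number field over which $Y$ and $\nS$ are defined. For an integer $t$, we define $Y_t\subset Y(\CC)$ as follows. A point $z$ is in $Y_t$ if, for some algebraic curve $\Gamma\subset\proj V_{z,\CC}$ of degree at most $t$, the germ of $Y\cap\Pi^{-1}(\Gamma)$ at $z$ has positive dimension.

\begin{lem}\label{constructible}
The set $Y_t$ is constructible and defined over $k_0$. Each of its points lies on a bi-algebraic subvariety of positive dimension contained in $Y$.
\end{lem}

\begin{proof}
Identify $V_{z,\CC}$ with de Rham cohomology. The pairs $(z,\Gamma)$ are then parametrized by a scheme of finite type over $k_0$. For each $j$, the $j$-jet of $\Pi$ at $z$ is computed from the Gauss--Manin connection, so it depends algebraically on $z$, over $k_0$. Let $(A,\mathfrak m)$ be the local ring of $Y\cap\Pi^{-1}(\Gamma)$ at $z$. It has positive dimension if and only if $\dim_\CC A/\mathfrak m^j\geq j$ for all $j$. Each of these conditions is closed and defined over $k_0$. The first claim follows from Chevalley's theorem.

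The Ax--Lindemann theorem of \cite[\S5]{BT} states that the Zariski closure in $\nS$ of an irreducible analytic component of the preimage, under the period map, of an algebraic variety is bi-algebraic. Applied to $\Gamma$, it gives the second claim.
\end{proof}

\subsection{Counting conjugates: proof of Theorem~\ref{finite}}
Replacing $Y$ by the Zariski closure of $\Sigma\cap Y$, we may assume that it is defined over a number field $k_0$. The theorem then follows from Lemma~\ref{constructible} and the next statement.

\begin{prop}\label{counting}
For $t$ large enough, $Y_t$ contains all but finitely many points of $\Sigma\cap Y$.
\end{prop}

\begin{proof}
Let $\cD$ be the set of the following data:
\begin{itemize}
\item a point $(C,[\omega])$ of $Y(\CC)$;
\item a polarized isomorphism $\Jac C\simeq\CC^g/(\ZZ^g+\tau\ZZ^g)$, with $\tau$ in Siegel's fundamental domain;
\item for $2\leq i\leq n$, a representative $a_i+\tau b_i$ of $P_i-P_1$, with $a_i,b_i\in[0,1]^g$.
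\end{itemize}
These data determine a basis of $H_1(C,Z;\ZZ)$. If $\omega$ corresponds to the linear form $w$ on $\CC^g$, its periods in this basis are
\[
\Pi=[\,w:w\tau:w(a_2+\tau b_2):\dots:w(a_n+\tau b_n)\,]\in\proj^{4g-4}(\CC).
\]
By \cite{PS}, the set $\cD$ and the map $\Pi$ on it are definable in $\RR_{\mathrm{an},\exp}$. The fibres of $\Pi$ are discrete, hence finite. So $\cD$ is a finite union of definable sets $\cD_j$, each of which $\Pi$ maps homeomorphically onto a subset of an affine chart.

Let $s\in\Sigma\cap Y$ have degree $D$ over $\QQ$, and lift it to $\cD$. The matrix lemma \cite{Au} gives $\|\mathrm{Im}\,\tau\|\ll D\,h(C)$. So the vectors of $\CC^g$ on which $w$ is evaluated above have squared norm $\ll D\,h(C)$ for the Riemann form. The map $\Jac C\to E_s$ has norm $d(s)^{1/2}$ for the Riemann forms. Scale $\omega$ so that $L=\ZZ+\tau_0\ZZ$, with $\tau_0$ reduced; it is a quadratic number of discriminant $-\Delta(s)$. By Theorem~\ref{galois}, each period is then $x+y\tau_0$ with integers $|x|,|y|\ll D^\kappa$. Hence the real and imaginary parts of the affine coordinates of $\Pi$ have degree at most $2$ and multiplicative height $\ll D^\kappa$, after increasing $\kappa$.

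The same holds for the conjugates of $s$ over $k_0$, which lie in $\Sigma\cap Y$. So one of the sets $\Pi(\cD_j)$ contains $\gg_Y D$ distinct points of this kind coming from conjugates of $s$. We use Pila's form of the Pila--Wilkie theorem (\cite{Pi09}, \cite[Theorem 3.6]{Pi11}). It covers these points by $O_Y(D^{1/2})$ blocks contained in $\Pi(\cD_j)$. A block is connected, and near each of its points it coincides with a smooth semialgebraic set, whose complexity is bounded independently of $s$.

If $D$ is large, some block contains two of the points, so it has positive dimension. Then $\Pi(\cD_j)$ contains a semialgebraic arc of bounded complexity through the period point of a conjugate $s'$ of $s$. This arc lifts to an arc in $Y$ through $s'$, and its complex Zariski closure is a curve of bounded degree. So $s'\in Y_t$ for some $t$ independent of $s$, and $s\in Y_t$ by Lemma~\ref{constructible}. By Theorem~\ref{galois}, only finitely many $s$ have small $D$.
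\end{proof}

\subsection{Monodromy and proof of Theorem~\ref{main}}
Let $Y$ be as in the theorem. It is defined over $\oQ$, and we may assume $\dim Y>0$. Choose a connected finite \'etale cover $Y^\circ$ of the smooth locus of $Y$ on which the algebraic monodromy group $G\subset\mathbf{GL}(V)$ is connected. Let $G^\pure$ be its image in $\mathbf{GL}(H)$. It is a semisimple normal subgroup of the generic Mumford--Tate group of $H$ \cite{An}. The isotypic components of $H_\CC$ under $G$ are compatible with the Hodge decompositions \cite{De}.

\begin{lem}\label{isotypic}
There is an isotypic component $H'$ of $H_\CC$ which contains $\omega^\pure$ at every point of $Y^\circ$. At most one $\QQ$-simple factor of $G^\pure$ acts non-trivially on $H'$.
\end{lem}

\begin{proof}
The centre of $\End_G(H)$ acts by endomorphisms of Hodge structures. At a point of $\Sigma$ it preserves $H^1(E_s)$, by multiplicity one, hence also the line $\CC\omega^\pure$. So $\omega^\pure$ lies in a single isotypic component there. One component $H'$ occurs on a Zariski dense set of points, and then it contains $\omega^\pure$ everywhere.

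As $H'$ contains a line defined over an imaginary quadratic field, $H'+\ol{H'}$ is defined over $\QQ$. The polarization makes $\ol{H'}$ dual to $H'$. So the kernel of $\mathrm{Lie}(G^\pure)_\CC$ on $H'$ is defined over $\QQ$. The complexified Lie algebra of a $\QQ$-simple factor therefore acts on $H'$ trivially or faithfully.

Suppose that two factors act faithfully. Then $H'=H_1\otimes H_2\otimes H_3$, where they act on $H_1$ and $H_2$ respectively, and the rest of the generic Mumford--Tate algebra acts on $H_3$. At a Hodge generic point, the Hodge cocharacter has a non-zero component in every $\QQ$-simple factor. It thus has at least two weights on each of $H_1$ and $H_2$, and at least three on $H'$. But it has only two weights on $H_\CC$.
\end{proof}

Below, a \emph{very general} point is a point outside a suitable countable union of proper subvarieties. The following fact is standard.

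\begin{lem}\label{normal}
If an irreducible subvariety $Y'\subset Y^\circ$ contains a very general point of $Y^\circ$, then the connected algebraic monodromy group of its smooth locus is normal in $G$.
\end{lem}

\begin{proof}
The irreducible subvarieties of $Y^\circ$ can be arranged in countably many families with smooth connected bases, in which their smooth loci form topological fibrations. A very general point lies only on members of dominant families. For such a family, the image of the fundamental group of a fibre is normal in that of the total space. The latter maps onto a subgroup of finite index of $\pi_1(Y^\circ)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{counting} and Lemma~\ref{constructible}, some $Y_t$ contains a dense open subset of $Y$. So through a very general $z\in Y^\circ$ there passes an irreducible $Y'\subset Y^\circ$ of positive dimension which lies over a bi-algebraic subvariety. Its connected monodromy group $N$ is normal in $G$ by Lemma~\ref{normal}. Let $\fn\subset\fg$ be the complex Lie algebras. The Zariski closure of the periods of $Y'$ is invariant under $N$ and has dimension $\dim Y'$. Hence
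\begin{equation}\label{tangent}
\fn\,\omega\subset\wT Y'\quad\text{at the general point of }Y'.
\end{equation}

\medskip
\noindent\textbf{Step 1}: \emph{$N$ acts non-trivially on $H'$.}

Suppose that it acts trivially. Replace $Y'$ by a finite cover of its smooth locus with monodromy group $N$. Then $[\omega^\pure]$ defines an algebraic map $Y'\to\proj H'$, and every curve in a fibre of this map is isoperiodic. A very general point of $Y'$ is very general in $Y^\circ$, and $Y$ is not isoperiodically ruled. So the map is generically finite, that is, $\wT Y'\cap W_{0,\CC}=0$ generically. Since $\fn\,\omega\subset W_{0,\CC}$, \eqref{tangent} gives $\fn\,\omega=0$.

Thus $\omega$ lies in $F^1(V_\CC^N)$. By the theorem of the fixed part \cite{SZ}, this subbundle is flat, so it contains $\wT Y'$. By Section~\ref{stratum}, the curve $C$ is constant on $Y'$. At a general point choose $\eta\in\wT Y'$ not proportional to $\omega$. It is a holomorphic form on $C$ whose relative periods $\int_{P_1}^{P_i}\eta$ stay constant as the zeros move along $Y'$. Their derivatives in the direction $\omega+\epsilon\eta$ are
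\[
\mathrm{Res}_{P_1}(\eta^2/\omega)-\mathrm{Res}_{P_i}(\eta^2/\omega).
\]
So all the residues of $\eta^2/\omega$ are equal. As their sum is zero, they vanish. Then $\eta$ vanishes at every $P_i$ and is proportional to $\omega$, a contradiction.

\medskip
\noindent\textbf{Step 2}: \emph{$\fg\,\omega\subset\wT Y$ on $Y^\circ$.}

Let $\fk\subset\fg$ be the kernel of the action on $H'$. By Step 1 and Lemma~\ref{isotypic}, we have $\fg=\fn+\fk$, and $H'$ is a sum of non-trivial simple $\fn$-modules. The preimage of $H'$ in $V_\CC$ contains $\omega$. The ideal $\fk$ acts on it through an $\fn$-submodule $U$ of $\Hom(H',W_{0,\CC})$. This module has no trivial constituent, so $U=[\fn,U]$ is also the image of $[\fn,\fk]\subset\fn$. Therefore $\fg\,\omega=\fn\,\omega$.

By \eqref{tangent} and continuity, $\fg\,\omega\subset\wT_zY$. Very general points are dense, so this inclusion holds on all of $Y^\circ$.

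\medskip
\noindent\textbf{Step 3}: \emph{conclusion.}

Fix a base point $y_0\in Y^\circ$. Let $\Omega$ be the set of pairs $(y,\gamma)$, where $\gamma:V_{y,\CC}\to V_{y_0,\CC}$ is a parallel transport followed by an element of $G(\CC)$. It is an algebraic $G$-torsor over $Y^\circ$ \cite[\S2]{BT}, and it is irreducible. By Step 2, the algebraic map $\Omega\to\proj V_{y_0,\CC}$, $(y,\gamma)\mapsto[\gamma\omega_y]$, has rank $\dim Y$ everywhere. The closure of its image thus has dimension $\dim Y$, and it contains the periods of $Y$. So $Y$ is bi-algebraic.

The fibres of $\Omega$ over the points of $\Sigma$ are Zariski dense in $\Omega$, and their images are $G$-orbits of $\oQ$-points. Hence this closure is defined over $\oQ$.
\end{proof}

\subsection{Simple Jacobians and proof of Corollary~\ref{curves}}

\begin{lem}\label{notruled}
An irreducible $Y\subset\nS$ containing a point with $A_{[\omega]}=\Jac C$ is not isoperiodically ruled.
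\end{lem}

\begin{proof}
The abelian subvarieties of given degree in the Jacobians are parametrized by a proper scheme over $Y$. So the points with $A_{[\omega]}\neq\Jac C$ form a countable union of closed subvarieties, all different from $Y$. Along an isoperiodic algebraic curve, $\omega$ comes from an isotrivial factor of the Jacobian \cite[Section 6.1]{KL}. If $A_{[\omega]}=\Jac C$ at one point of the curve, the whole Jacobian is isotrivial. Then $C$ is constant by Torelli's theorem, and so is $[\omega]$, which is absurd. So every isoperiodic algebraic curve lies in the above union.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
Some irreducible component $Y$ of the closure of the points of $\Sigma$ over $M$ dominates $M$. For this $Y$ we have $G^\pure=\mathbf{Sp}(H)$, so its very general Jacobian is simple. By Lemma~\ref{notruled} and Step 2 above, $\fg\,\omega\subset\wT Y$.

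The kernel of $G\to G^\pure$ is $\Hom(H,U)$ for a rational subspace $U\subset W_0$. Let $V'\subset V$ be the kernel of the map to the $G$-coinvariants. It is an extension of $H$ by $U$, and $\fg\,\omega=V'_\CC$. The coinvariants form a quotient mixed Hodge structure of type $(0,0)$, so $\omega\in V'_\CC$ everywhere. Hence $\wT Y=V'_\CC$.

Thus $Y$ is defined by rational linear equations in the period charts, and $\wT Y$ surjects onto $H_\CC$. The cone over $Y$ is an affine invariant submanifold of full rank. By \cite[Theorem 1.1]{MiW}, it is the whole stratum or a hyperelliptic locus.
\end{proof}

\end{document}
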